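\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{separabletheorem}{The separable Stone--Weierstrass theorems}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}

\title[Naimark's problem and the Stone--Weierstrass problem]
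{A nuclear counterexample to Naimark's problem and to the
Stone--Weierstrass problem in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct in ZFC a proper unital inclusion $\cB\subsetneq\cA$ of simple,
nuclear, infinite-dimensional $C^*$-algebras, each with a single class of
irreducible representations, such that $\cB$ separates the pure states of
$\cA$, and even its factor states. This answers the general noncommutative
Stone--Weierstrass problem negatively. Both algebras also satisfy all the
conclusions of Tanaka's theorem on Naimark's problem: they contain a CAR
algebra whose trace has only one state extension, and this extension is a
trace with a faithful separable GNS representation. The algebras have norm
density $2^{\aleph_0}$. The Stone--Weierstrass problem for norm separable
algebras is not decided here.
\end{abstract}
\maketitle

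\section{Introduction}\label{sec:intro}

A \emph{counterexample to Naimark's problem} \cite{Naimark} is a
$C^*$-algebra that has one irreducible representation up to unitary
equivalence but is not an algebra of compact operators. Tanaka
\cite{Tanaka} recently found such an algebra in ZFC, acting faithfully on a
separable Hilbert space.

The \emph{Stone--Weierstrass problem} goes back to Kaplansky
\cite{Kaplansky}. In the unital case, it asks whether a unital
$C^*$-subalgebra that separates the pure states must be the whole algebra.
The answer is affirmative for type~I algebras \cite{Kaplansky}, and for
subalgebras that separate the weak$^*$ closure of the pure states
\cite{Glimm}. The positive results closest to our setting are these.

\begin{separabletheorem}
Let $B\subseteq A$ be a unital inclusion of norm separable $C^*$-algebras.
Then $B=A$ if $B$ is nuclear and separates the pure states of $A$
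\cite{Sakai}, or if $B$ separates the factor states of $A$
\cite{AB,Longo,Popa}.
\end{separabletheorem}

If $A$ has only one irreducible representation, then every subalgebra acting
irreducibly in it separates the pure states. The compact operators have no
proper irreducible $C^*$-subalgebra. We show that a counterexample to
Naimark's problem can have one.

\begin{theorem}\label{thm:main}
There is a proper unital inclusion $\cB\subsetneq\cA$ of simple, nuclear,
infinite-dimensional $C^*$-algebras with the following properties.
\begin{enumerate}
\item Each of $\cA$ and $\cB$ has exactly one irreducible representation up
to unitary equivalence, and that of $\cA$ restricts to that of $\cB$.
\item The algebra $\cB$ separates the factor states of $\cA$, and in
particular its pure states.
\item The algebra $\cB$ contains a unital copy $C$ of the CAR algebra whose
trace has exactly one state extension to $\cA$, and to $\cB$. On each algebra
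this extension is the only tracial state, and its GNS representation is
faithful on a separable Hilbert space.
\end{enumerate}
\end{theorem}

The proof takes place in ZFC. Each of the two algebras has every property
listed in \cite[Theorem~1.1]{Tanaka}. The additional conclusions are
nuclearity and, chiefly, the proper inclusion satisfying~(2).

\subsection*{Relation to earlier constructions}
The first counterexample to Naimark's problem was obtained by Akemann and
Weaver from Jensen's diamond \cite{AW}. Farah and Hirshberg obtained nuclear
ones from the same axiom \cite{FH}, and Calder\'on and Farah weakened the
set-theoretic hypothesis \cite{CF}. The constructions in ZFC are Tanaka's
\cite{Tanaka} and a transfinite one released by OpenAI \cite{OpenAI}. Neither
of their main theorems asserts nuclearity or concerns subalgebras that
separate pure states. We know of no earlier counterexample to the
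Stone--Weierstrass problem, even under additional axioms.

Sections~\ref{sec:glue} and~\ref{sec:trace} adapt Tanaka's method. The
unitaries made of a shell sum and a rank-one defect are his, as are the
recovery of the atomic model from finite relations and the vanishing of
defects under the trace. We apply pure-state homogeneity \cite{KOS} inside a
separable subalgebra that determines a given state; this device occurs in
\cite{AWW}, \cite[\S8]{CF} and \cite{OpenAI}.

The new part is the inclusion built in
Sections~\ref{sec:stages}--\ref{sec:factor}. It uses a standard family of
mutually unbiased bases; compare \cite{WF,CCKS}. The idea of inserting a new
fibre at every point of a compact space, one point at a time, is borrowed
from the examples of Bishop and de~Leeuw \cite{BdL} and from Fedorchuk's
resolutions \cite{Fedorchuk}.

\subsection*{A clarification of separability}
The theorems quoted above assume norm separability. Our algebras act
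faithfully on a separable Hilbert space but are not norm separable, so those
theorems do not apply. The pure-state problem for norm separable algebras is
left open.

Teleman's preprint \cite{Teleman} asserts the factor-state theorem with no
separability hypothesis, and the preprint \cite{Ansari} announces a solution
of the pure-state problem. Theorem~\ref{thm:main} contradicts the former
assertion, and any affirmative solution of the latter problem in full
generality. We have not traced the disagreement to particular steps in those
texts. It already follows from Proposition~\ref{prop:distance} and
Theorem~\ref{thm:factor}, whose proofs use only basic operator algebra
theory.

\subsection*{Outline of the proof}
We first build an inclusion $B\subseteq A$ and an element
\[
 F=\tfrac12(1+Y_+-Y_-)\in A,
\]
where $Y_+$ and $Y_-$ are orthogonal positive contractions. At every finite
stage, $Y_+$ and $Y_-$ are tied to two unbiased bases. The normalized trace
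is the average of the vector states of either basis, and this keeps $F$ at
distance $\frac12$ from $B$.

The bases are organized in a tree. In a factor representation $\pi$, the
elements $\pi(Y_\pm)$ can fail to belong to $\pi(B)''$ only because of a
single branch $t$ of the tree, and then only one of the two is affected.
Along each branch we insert a copy of the entire inclusion, in such a way
that the affected element is a $1$-Lipschitz function of the inserted copy
of $F$, with coefficients in $B$. The inserted algebra is again represented
factorially. Because of the coefficient $\frac12$ in $F$, any error bound for
approximating $F$ from the weak closure of $B$, valid in all factor
representations, can therefore be halved. It follows that
$\pi(A)''=\pi(B)''$.

A pure state meets only countably many branches in this recursion, so it is
determined on a separable subalgebra of $B$. This permits us to join all
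irreducible classes by Tanaka's unitaries. Adjoining the same unitaries to
$B$ and to $A$ produces $\cB$ and $\cA$.

\subsection*{Organization}
The finite stages are set up in Section~\ref{sec:stages}, and the inclusion
$B\subseteq A$ in Section~\ref{sec:inclusion}. Its factor representations are
analysed in Section~\ref{sec:factor}. The irreducible classes are joined in
Section~\ref{sec:glue}. Section~\ref{sec:trace} treats the trace and finishes
the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:consequences}
records two corollaries.

\subsection*{Conventions}
Inner products are linear on the left, and $\BB(K)$ is the algebra of bounded
operators on $K$. Factor representations, including irreducible ones, are
nonzero and unital. A factor state is a state whose GNS representation is a
factor representation. States and representations are extended normally to
the bidual without change of notation. For $D_1\subseteq D_2$ we regard
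$D_1^{**}$ as a subalgebra of $D_2^{**}$; then $D_1^{**}\cap D_2=D_1$.

We use the following standard facts on nuclearity \cite{BO}. Subhomogeneous
algebras are nuclear. Nuclearity passes to quotients, corners, extensions and
algebras generated by two commuting nuclear subalgebras. An algebra is
nuclear if each of its finite subsets lies arbitrarily near a nuclear
subalgebra. Finally, if $M$ is a type~I factor or the weak closure of a
nuclear algebra, then the product map on $M\odot M'$ is continuous for the
minimal tensor norm.

\section{The separable stages}\label{sec:stages}

We construct matrix algebras $C_n$ inside homogeneous algebras $A_n$. The
connecting maps are chosen so that $A_{n+1}$ contains many homomorphic images
of the pair $C_n\subseteq A_n$.

\subsection{A tree of almost orthogonal projections}
Put $W_0=\{+,-\}$. Given a set $W_{n-1}$ whose size is a power of two,
identify it with a finite field $\FF$ and fix a nontrivial additive character
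$\chi:\FF\to\{\pm1\}$. Set
\[
 W_n=W_{n-1}\times\FF^2,\qquad d_n=|\FF|^2,\qquad
 \delta_n=|\FF|^{-1}=2^{-3^{n-1}}.
\]
We call $w=(a,b_1,b_2)\in W_n$ a \emph{child} of $a$, and attach to it the
real unit vector
\[
 \eta_w(x_1,x_2)=\delta_n\,\chi(ax_1x_2+b_1x_1+b_2x_2)
 \quad\text{in }\ell^2(\FF^2)=\mathbb C^{d_n}.
\]
The children of one parent give an orthonormal basis. If $w,w'$ have
different parents, summation over $x_2$ in $\ip{\eta_w}{\eta_{w'}}$ leaves
exactly one value of $x_1$, and the inner product is $\pm\delta_n$. The
projections $k_w\in M_{d_n}$ onto $\mathbb C\eta_w$ thus satisfy
\begin{equation}\label{eq:unbiased}
 \sum_{w\text{ child of }v}k_w=1,\qquad
 \norm{k_wk_{w'}}\le\delta_n\quad(w\ne w'\text{ in }W_n).
\end{equation}

Write $v\preceq w$ if $w$ equals or descends from $v$, and let $w|j$ be the
ancestor of $w$ in $W_j$. The \emph{sign} of $w$ is $w|0$. The same notation
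applies to the set $X$ of infinite branches. Put
\[
 V_n=\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_n},\qquad
 Q_n=\BB(V_n),\qquad Q=\overline{\textstyle\bigcup_nQ_n},
\]
with $V_0=\mathbb C$. For $v\in W_j$ and $v\preceq w\in W_n$, define
\[
 k_{v,w}=k_{w|j+1}\cdots k_{w|n},\qquad q_w=k_{w|0,w},
\]
where an empty product is $1$. For fixed $v$ and $n$, the $k_{v,w}$ are
orthogonal projections with sum $1$. The projection $q_w$ is minimal in
$Q_n$, with range spanned by $\xi_w=\eta_{w|1}\otimes\dots\otimes\eta_{w|n}$.
The $\xi_w$ of either sign form a real orthonormal basis of $V_n$, and
\begin{equation}\label{eq:opposite}
 \ip{\xi_w}{\xi_{w'}}^2=(\dim V_n)^{-1}
 \quad\text{if $w,w'\in W_n$ have opposite signs}.
\end{equation}

\subsection{The connecting maps}
For $0\le\alpha\le\beta\le1$ and $r\in[0,1]$, let
\[
 c(\alpha,\beta,r)=\min\{\max\{r,\alpha\},\beta\}.
\]
A function $c(\alpha,\beta,\cdot)$ will be called a \emph{clamp}. Clamps are
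nondecreasing and $1$-Lipschitz, and
\begin{gather}
 c\bigl(\alpha,\beta,c(\alpha',\beta',r)\bigr)
 =c\bigl(c(\alpha,\beta,\alpha'),c(\alpha,\beta,\beta'),r\bigr),
 \label{eq:compose}\\
 0\le c(\alpha,\beta,r)-\alpha\le\min\{r,\beta-\alpha\}.\label{eq:clampbound}
\end{gather}
We apply $c$ to commuting triples of operators by functional calculus. As
$c(0,0,0)=0$, this is compatible with nonunital homomorphisms.

Let $Z_n$ be the space obtained by gluing copies of $[0,1]$, indexed by
$W_n$, at $0$. Let $Y_w\in C(Z_n)$ be the coordinate on the copy indexed by
$w$, extended by zero. Then $C(Z_n)$ is the universal unital $C^*$-algebra
generated by mutually orthogonal positive contractions $Y_w$, $w\in W_n$. We
shall choose finite sets $G_n$ and put
\[
 E_n=\BB(\ell^2(G_n)),\qquad C_n=Q_n\otimes E_1\otimes\dots\otimes E_n,
 \qquad A_n=C_n\otimes C(Z_n).
\]
In particular $A_0=C(Z_0)$ contains the positive contraction
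\begin{equation}\label{eq:F}
 F=\tfrac12(1+Y_+-Y_-).
\end{equation}

The step from $A_n$ to $A_{n+1}$ depends on a finite list of intervals
$[\alpha_i,\beta_i]\subseteq[0,1]$, $i\in J_n$, which will be specified after
Lemma~\ref{lem:test}. Given the list, let
\[
 G_{n+1}=\{*\}\sqcup(W_n\times J_n)\sqcup N_{n+1},
\]
where the padding set $N_{n+1}$ is chosen so that $|G_{n+1}|$ is a power of
two and $|N_{n+1}|\ge|G_{n+1}|/2$. For $v\in W_n$, define diagonal elements
$\ell_v\le u_v$ of $E_{n+1}$ by
\[
 (\ell_v(g),u_v(g))=
 \begin{cases}
  (0,1),&g=*,\\
  (\alpha_i,\beta_i),&g=(v,i),\\
  (0,0),&\text{otherwise}.
 \end{cases}
\]
Embed $A_n$ in $A_{n+1}$ by the natural inclusion on $C_n$ and by
\begin{equation}\label{eq:connect}
 Y_v\longmapsto c(\ell_v,u_v,\widetilde Y_v),\qquad\text{where}\quad
 \widetilde Y_v=\sum_{w\text{ child of }v}k_wY_w.
\end{equation}
These images commute with $C_n$. They are mutually orthogonal: at $g=*$ they
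equal the $\widetilde Y_v$, and at any other $g$ at most one is nonzero.
Hence \eqref{eq:connect} defines a unital homomorphism. It is injective
because each $\widetilde Y_v$ has spectrum $[0,1]$, and we treat it as an
inclusion.

\begin{lemma}[Expansion along the tree]\label{lem:expansion}
For $v\in W_j$ and $v\preceq w\in W_n$, there are diagonal elements
$0\le\ell_{v,w}\le u_{v,w}\le1$ of $E_{j+1}\otimes\dots\otimes E_n$ such that
\begin{equation}\label{eq:expansion}
 Y_v=\sum_{v\preceq w\in W_n}k_{v,w}\,c(\ell_{v,w},u_{v,w},Y_w).
\end{equation}
The elements $L_{v,n}=\sum_wk_{v,w}\ell_{v,w}\in C_n$ increase with $n$, and
\begin{equation}\label{eq:remainder}
 Y_v-L_{v,n}=\sum_{v\preceq w\in W_n}k_{v,w}\,y_{v,w},
\end{equation}
where $y_{v,w}$ commutes with $Q_n$, $0\le y_{v,w}\le Y_w$, and
$y_{v,w}\le u_{v,w}-\ell_{v,w}$.
\end{lemma}
\begin{proof}
Start with $\ell_{v,v}=0$ and $u_{v,v}=1$. For a child $w'$ of $w$, put
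\begin{equation}\label{eq:recursion}
 \ell_{v,w'}=c(\ell_{v,w},u_{v,w},\ell_w),\qquad
 u_{v,w'}=c(\ell_{v,w},u_{v,w},u_w).
\end{equation}
By \eqref{eq:connect}, $Y_w=\sum_{w'}k_{w'}c(\ell_w,u_w,Y_{w'})$, summed over
the children of $w$. So \eqref{eq:compose} gives \eqref{eq:expansion} by
induction. Monotonicity follows from $\ell_{v,w'}\ge\ell_{v,w}$, and the
bounds on $y_{v,w}=c(\ell_{v,w},u_{v,w},Y_w)-\ell_{v,w}$ are
\eqref{eq:clampbound}.
\end{proof}

\begin{lemma}[Commutator estimate]\label{lem:commutator}
If $a\in A_{n-1}$ and $w\in W_n$, then $\norm{[a,k_w]}\le4\delta_n\norm a$.
\end{lemma}
\begin{proof}
Evaluate at a point of $Z_n$ on the interval indexed by $w'$. There each
$\widetilde Y_v$ is a multiple of $k_{w'}$. Hence $a$ takes a value
$a_0(1-k_{w'})+a_1k_{w'}$, with $a_0,a_1\in C_{n-1}\otimes E_n$ of norm at
most $\norm a$. Its commutator with $k_w$ is $(a_1-a_0)[k_{w'},k_w]$, and
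\eqref{eq:unbiased} applies.
\end{proof}

\subsection{Test representations}
Let $\cL_n=V_n\otimes\ell^2(G_1\times\dots\times G_n)\otimes V_n$. For
$r\in[0,1]$, put $r_+=\max\{2r-1,0\}$ and $r_-=\max\{1-2r,0\}$. Define a
representation $\theta_{n,r}$ of $A_n$ on $\cL_n$ by letting $C_n$ act on the
first two tensor factors and setting
\[
 \theta_{n,r}(Y_w)=r_\varepsilon\,(1\otimes1\otimes q_w)
 \qquad(w\in W_n\text{ of sign }\varepsilon).
\]
These operators are mutually orthogonal because $r_+r_-=0$. The map
$r\mapsto\theta_{n,r}(a)$ is continuous for $a\in A_n$ and constant for
$a\in C_n$.

\begin{lemma}[Diagonal form of $F$]\label{lem:test}
Whatever lists were used to construct $A_n$, there are an orthonormal basis
$(\zeta_i)_{i\in\{*\}\sqcup J_n}$ of $\cL_n$ and intervals
$[\alpha_i,\beta_i]\subseteq[0,1]$, $i\in J_n$, such that for all $r\in[0,1]$,
\begin{equation}\label{eq:test}
 \theta_{n,r}(F)\zeta_*=r\zeta_*,\qquad
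 \theta_{n,r}(F)\zeta_i=c(\alpha_i,\beta_i,r)\zeta_i\quad(i\in J_n).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:expansion}, $\theta_{n,r}(F)$ is diagonal in the variable
$g=(g_1,\dots,g_n)$. We fix $g$ and work on $V_n\otimes V_n$.

Suppose first that $g=(*,\dots,*)$. All clamps in \eqref{eq:expansion} are
then the identity, so $F$ acts as
\[
 \tfrac12(1+r_+e_+-r_-e_-),\qquad
 e_\varepsilon=\sum_{w\in W_n,\ w|0=\varepsilon}q_w\otimes q_w.
\]
The unit vector
$\zeta_*=(\dim V_n)^{-1/2}\sum_{w|0=\varepsilon}\xi_w\otimes\xi_w$ does not
depend on $\varepsilon$, since both bases are real. By \eqref{eq:opposite},
$e_+(\xi_w\otimes\xi_w)=(\dim V_n)^{-1/2}\zeta_*$ for $w$ of sign $-$. Thus
$e_+e_-$ is the projection onto $\mathbb C\zeta_*$, and $e_+,e_-$ commute. On
their four joint eigenspaces, $F$ acts by the clamps $r$,
$\max\{r,\frac12\}$, $\min\{r,\frac12\}$ and $\frac12$. The first eigenspace
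is $\mathbb C\zeta_*$.

Otherwise, let $j$ be least with $g_j\ne*$. There is a sign $\varepsilon$
such that $\ell_v(g_j)=u_v(g_j)=0$ for all $v\in W_{j-1}$ of sign
$-\varepsilon$. By \eqref{eq:recursion}, $Y_{-\varepsilon}$ vanishes at $g$.
Use the basis $\xi_w\otimes\xi_{w'}$ with $w,w'$ of sign $\varepsilon$, and
write $\alpha=\ell_{\varepsilon,w}(g)$, $\beta=u_{\varepsilon,w}(g)$. If
$w\ne w'$, then $F$ acts on this vector by the constant
$\frac12(1+\varepsilon\alpha)$. If $w=w'$, it acts by
\[
 \tfrac12\bigl(1+\varepsilon\,c(\alpha,\beta,r_\varepsilon)\bigr)=
 \begin{cases}
  c\bigl(\frac{1+\alpha}2,\frac{1+\beta}2,r\bigr),&\varepsilon=+,\\[2pt]
  c\bigl(\frac{1-\beta}2,\frac{1-\alpha}2,r\bigr),&\varepsilon=-.
 \end{cases}
\]
All these functions are clamps.
\end{proof}

We complete the recursion by constructing $A_{n+1}$ from the list given by
Lemma~\ref{lem:test} for $A_n$. Put
\[
 C=\overline{\textstyle\bigcup_nC_n}\ \subseteq\
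 A_\infty=\overline{\textstyle\bigcup_nA_n}.
\]
All matrix sizes are powers of two, so $C$ is the CAR algebra. Its trace is
denoted by $\tau$.

Fix $v\in W_n$. Identify $\BB(\cL_n)$ with a corner of $E_{n+1}$ by sending
$\zeta_*$ to the basis vector $*$ and $\zeta_i$ to the basis vector $(v,i)$.
For $a\in A_n$, regard $r\mapsto\theta_{n,r}(a)$ as an element of
$E_{n+1}\otimes C[0,1]$, and substitute $\widetilde Y_v$ for $r$. This
defines a nonunital homomorphism $\theta_v:A_n\to A_{n+1}$. Its range
commutes with $C_n$ and with $k_w$ for every child $w$ of $v$. Comparing
\eqref{eq:test} with \eqref{eq:connect}, we obtain
\begin{equation}\label{eq:copy}
 \theta_v(F)=Y_v,\qquad \theta_v(C_n)\subseteq E_{n+1}.
\end{equation}

\section{The self-similar inclusion}\label{sec:inclusion}

\subsection{Shell sums along a branch}
Let $\fP=\prod_{n\ge0}A_n$, and let $\fP_0$ be its ideal of null sequences.
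We identify $A_\infty$ with the image in $\fP/\fP_0$ of the norm convergent
sequences. A sequence and its class will usually have the same name.

Fix $t\in X$. Consider bounded sequences $x=(x_m)_{m\ge0}$ such that
$x_m\in A_{m+1}$ commutes with $Q_m$ and with $k_{t|m+1}$. Define
$\Sigma_t(x)\in\fP$ by $\Sigma_t(x)_0=0$ and
\begin{equation}\label{eq:sigma}
 \Sigma_t(x)_n=\sum_{m=0}^{n-2}(q_{t|m}-q_{t|m+1})x_m+q_{t|n-1}x_{n-1}
 \qquad(n\ge1).
\end{equation}
The projections in this sum are orthogonal, and each commutes with its
coefficient. Hence $\Sigma_t$ is a $*$-homomorphism. In $\fP/\fP_0$, the
element $\Sigma_t(x)$ commutes with every $q_{t|j}$, and
\begin{equation}\label{eq:local}
 (1-q_{t|j})\Sigma_t(x)=(1-q_{t|j})\Sigma_t(x)_j\in A_j.
\end{equation}
The other part, $q_{t|j}\Sigma_t(x)$, depends only on the $x_m$ with
$m\ge j$.

Define an endomorphism $\Lambda_t$ of $\fP$, and elements $\ell^t_j\le u^t_j$
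for $j\ge0$, by
\begin{gather*}
 \Lambda_t(a)=\Sigma_t\bigl((\theta_{t|m}(a_m))_m\bigr),\\
 \ell^t_j=\Sigma_t\bigl((\ell_{t|j,t|m})_m\bigr),\qquad
 u^t_j=\Sigma_t\bigl((u_{t|j,t|m})_m\bigr),
\end{gather*}
where the terms with $m<j$ in the second line are zero. The algebra
$\prod_nC_n$ contains $\ell^t_j$ and $u^t_j$, and it is
$\Lambda_t$-invariant by \eqref{eq:copy}. Since the range of $\theta_{t|m}$
commutes with $C_m$, in $\fP/\fP_0$ we have that
\begin{equation}\label{eq:commute}
 \Lambda_t(\fP)\text{ commutes with }\ell^t_j,\ u^t_j\text{ and }
 q_{t|j}(E_1\otimes\dots\otimes E_j).
\end{equation}
For $m\ge j$, equations \eqref{eq:expansion} and \eqref{eq:copy} give
\[
 q_{t|m}Y_{t|j}=q_{t|m}\,c\bigl(\ell_{t|j,t|m},u_{t|j,t|m},\theta_{t|m}(F)\bigr).
\]
Summing over the projections in \eqref{eq:sigma}, with $F$ viewed as a
constant sequence, yields the basic identity in $\fP/\fP_0$:
\begin{equation}\label{eq:basic}
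 q_{t|j}Y_{t|j}=c\bigl(\ell^t_j,u^t_j,\Lambda_t(F)\bigr).
\end{equation}

\subsection{The two algebras}
Let $\fA^0$ and $\fB^0$ consist of the convergent sequences in $\prod_nA_n$
and $\prod_nC_n$, respectively. For $T\subseteq X$, put $\fB^0_T=\fB^0$ and
define increasing sequences of algebras by
\begin{align*}
 \fA^{h+1}&=C^*\bigl(\fA^0,\ \ell^t_j,\ u^t_j,\ \Lambda_t(\fA^h):
                     t\in X,\ j\ge0\bigr),\\
 \fB_T^{h+1}&=C^*\bigl(\fB^0,\ \ell^t_j,\ u^t_j,\ \Lambda_t(\fB_T^h):
                     t\in T,\ j\ge0\bigr).
\end{align*}
Let $\fA$ and $\fB_T$ be the closures of their unions. Then
$\Lambda_t(\fA)\subseteq\fA$ for all $t$, and
$\Lambda_t(\fB_T)\subseteq\fB_T$ for $t\in T$. Let $A$ and $B_T$ be the
images of $\fA$ and $\fB_T$ in $\fP/\fP_0$, and put $B=B_X$. Thus
\[
 C=B_\emptyset\subseteq B_T\subseteq B\subseteq A,
\]
and $B_T$ is separable when $T$ is countable.

\begin{proposition}\label{prop:distance}
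One has $\dist(F,B)=\frac12$. In particular, $B\ne A$.
\end{proposition}
\begin{proof}
An element of $B$ is represented by a sequence $b_n\in C_n$. The number
$\ip{\theta_{n,r}(b_n)\zeta_*}{\zeta_*}$ does not depend on $r$, whereas
$\ip{\theta_{n,r}(F)\zeta_*}{\zeta_*}=r$. Taking $r=0$ and $r=1$ gives
$\norm{F-b_n}\ge\frac12$ for every $n$. The scalar $\frac12$ attains this
bound.
\end{proof}

The next proposition is not needed until Section~\ref{sec:glue}.

\begin{proposition}\label{prop:simple}
The algebra $B$ is simple and nuclear.
\end{proposition}
\begin{proof}
The algebra $B$ is generated by $\bigcup_nC_n$ and certain elements
$a=\Sigma_t(x)$ with $x_m\in E_1\otimes\dots\otimes E_{m+1}$. For such an
$a$, the $j$th term $a_j$ lies in $C_{j-1}\otimes E_j$, so it commutes with
the tensor factor $M_{d_j}$. Since $q_{t|j}\le k_{t|j}$, applying
\eqref{eq:local} to $a$ and $a^*$ gives
\begin{equation}\label{eq:split}
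 a=(1-k_{t|j})a_j+k_{t|j}\,a\,k_{t|j}.
\end{equation}

\emph{Simplicity.}
Let $b=(b_n)$ be a $*$-polynomial in these generators, involving a finite set
$T$ of branches. For large $j$, choose a nonzero projection $e\in M_{d_j}$
orthogonal to all $k_{t|j}$, $t\in T$. Then $b_j\in C_{j-1}\otimes E_j$, and
\eqref{eq:split} gives $eb=eb_j$. A nonzero unital representation $\pi$ of
$B$ is isometric on $C_j$, so
\[
 \norm{\pi(b)}\ge\limsup_j\norm{eb_j}=\limsup_j\norm{b_j}=\norm b.
\]
Thus every such representation is faithful.

\emph{Nuclearity.}
We show by induction that $\fB_X^h$ is nuclear. This is equivalent to
nuclearity of its image $B^h$ in $B$, because the kernel is
$\bigoplus_nC_n$. We have $B^0=C$. Assume that $\fB_X^h$ is nuclear, and let
$D_{t,j}\subseteq B^{h+1}$ be generated by $C_j$, $\Lambda_t(\fB_X^h)$ and
the $\ell^t_i,u^t_i$ with $i\le j$.

Write $q=q_{t|j}$, a minimal projection of $Q_j$. By \eqref{eq:local},
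$D_{t,j}\cong Q_j\otimes D'$, where $D'$ is generated by
\[
 q\Lambda_t(\fB_X^h)\quad\text{and}\quad
 C^*\bigl(q(E_1\otimes\dots\otimes E_j),\ q\ell^t_i,\ qu^t_i:i\le j\bigr).
\]
The first algebra is nuclear, and it commutes with the second by
\eqref{eq:commute}. The second is subhomogeneous: it is the image under
$q\Sigma_t$ of an algebra of sequences $x_m\in E_1\otimes\dots\otimes E_m$
that are diagonal in all factors after the $j$th. Hence $D_{t,j}$ is nuclear.

Now take finitely many generators of $B^{h+1}$, involving a finite set $T$ of
branches. By \eqref{eq:unbiased} and Gram--Schmidt, for large $j$ there are
mutually orthogonal projections $k'_{t,j}\in M_{d_j}$, $t\in T$, with
$\norm{k'_{t,j}-k_{t|j}}\to0$. The algebra
\[
 \Bigl(1-\sum_{t\in T}k'_{t,j}\Bigr)(C_{j-1}\otimes E_j)\ \oplus\
 \bigoplus_{t\in T}k'_{t,j}D_{t,j}k'_{t,j}\ \subseteq\ B^{h+1}
\]
is nuclear and contains $C_{j-1}\otimes E_j$. For each chosen generator
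$a=\Sigma_t(x)$ and all large $j$, it contains
$(1-k'_{t,j})a_j+k'_{t,j}ak'_{t,j}$, which tends to $a$ by \eqref{eq:split}.
Therefore $B^{h+1}$ is nuclear, and so is
$B=\overline{\bigcup_hB^h}$.
\end{proof}

\section{All factor representations}\label{sec:factor}

We prove that $A$ and $B$ have the same weak closure in every direct sum of
factor representations. The first task is to attach at most one branch to a
factor representation.

\subsection{The central projection of a branch}
In $C^{**}\subseteq A^{**}$, form the monotone limits
\[
 p_{t,j}=\inf_nk_{t|j,t|n},\qquad p_t=p_{t,0}=\inf_nq_{t|n},\qquad
 z_t=\sup_jp_{t,j},\qquad L_v=\sup_nL_{v,n}.
\]
Put $\Delta_v=Y_v-L_v\ge0$. The projection $p_{t,j}$ commutes with $Q_j$ and
$q_{t|j}p_{t,j}=p_t$. Thus $p_{t,j}$ is a finite sum of conjugates of $p_t$
by matrix units of $Q_j$. If $\Sigma_t(x)\in A$, then it commutes with $p_t$,
and \eqref{eq:local} gives
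\begin{equation}\label{eq:offbranch}
 (1-p_t)\Sigma_t(x)\in A_\infty^{**}.
\end{equation}

\begin{lemma}\label{lem:central}
The projections $z_t$, $t\in X$, are mutually orthogonal and central in
$A^{**}$.
\end{lemma}
\begin{proof}
If $t\ne t'$, then $p_{t,j}p_{t',j}=p_{t,j}k_{t|n}k_{t'|n}p_{t',j}$ has norm
at most $\delta_n$ for all large $n$. Hence $z_tz_{t'}=0$. For $a\in A_i$ and
$j\ge i$, Lemma~\ref{lem:commutator} gives
\[
 \norm{[a,p_{t,j}]}\le4\norm a\sum_{n>j}\delta_n.
\]
Letting $j\to\infty$ shows that $z_t$ commutes with $A_\infty^{**}$. The
remaining generators of $A$ have the form $\Sigma_{t'}(x)$. By
\eqref{eq:offbranch}, each is the sum of an element of $A_\infty^{**}$ and an
element of $p_{t'}A^{**}p_{t'}$. The latter commutes with $z_t$ because
$z_tp_{t'}$ is $p_{t'}$ or $0$.
\end{proof}

\begin{lemma}[Representations without a branch]\label{lem:generic}
If $\pi$ is a direct sum of factor representations of $A$ and $\pi(z_t)=0$
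for all $t$, then $\pi(A)\subseteq\pi(C)''$.
\end{lemma}
\begin{proof}
By \eqref{eq:offbranch}, $\pi(A)''=\pi(A_\infty)''$, and the same holds for
each summand. It suffices to show that $\pi(\Delta_v)=0$ for all $v$. For
this we may assume that $\pi$ is a factor representation.

Fix $v\in W_j$ and $m\ge j$. Let $v'$ range over the elements of $W_m$ with
$v\preceq v'$, and put $M_{v',n}=\sum_{v'\preceq w\in W_n}Y_w$ for $n\ge m$.
By \eqref{eq:remainder},
\[
 \Delta_v\le\sum_{v\preceq w\in W_n}k_{v,w}Y_w\le\sum_{v'}k_{v,v'}M_{v',n},
 \qquad \sum_{v'}M_{v',n}\le1.
\]
The element $M_{v',n}$ is central in $A_n$. Along a free ultrafilter,
$\pi(M_{v',n})$ therefore converges weakly to an element of the centre of
$\pi(A_\infty)''$, that is, to a scalar $\nu(v')\ge0$. These scalars have sum
at most $1$. For a vector state $\omega$ of $\pi$, we get
\[
 \omega(\Delta_v)\le\sum_{v'}\nu(v')\,\omega(k_{v,v'})
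 \le\max_{v'}\omega(k_{v,v'}).
\]
Thus the nodes $v'\succeq v$ with $\omega(k_{v,v'})\ge\omega(\Delta_v)$ form
a finitely branching tree that meets every level $m\ge j$. By K\"onig's
lemma it has a branch $t$. Then
$\omega(\Delta_v)\le\omega(p_{t,j})\le\omega(z_t)=0$.
\end{proof}

Suppose now that $\pi:A\to\BB(K)$ satisfies $\pi(z_t)=1$. In formulas on $K$
we shall omit the symbol $\pi$. The homomorphism $a\mapsto p_t\Lambda_t(a)$
on $\fA$ annihilates finitely supported sequences, and hence $\fP_0$. It
induces a possibly degenerate representation
\[
 \pi_t:A\to\BB(p_tK),\qquad \pi_t(a)=p_t\Lambda_t(a).
\]
Operators on $p_tK$ are extended by zero to $K$.

\begin{lemma}[Representations at a branch]\label{lem:branch}
Suppose that $\pi(z_t)=1$. Then, on $K$,
\begin{align}
 Y_v&=L_v\qquad(v\not\preceq t),\label{eq:off}\\
 q_vY_v&=(q_v-p_t)L_v+c\bigl(p_t\ell^t_j,\,p_tu^t_j,\,\pi_t(F)\bigr)
 \qquad(v=t|j).\label{eq:on}
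\end{align}
In particular, $\pi(A_\infty)$ lies in the von Neumann algebra generated by
$\pi(C)$, $\pi_t(F)$ and the $p_t\ell^t_j$, $p_tu^t_j$. If $\pi$ is a factor
representation, then $\pi_t$ is zero or a factor representation.
\end{lemma}
\begin{proof}
Let $v\preceq v'$ and $v'\not\preceq t$. By \eqref{eq:remainder}, $\Delta_v$
commutes with $k_{v,v'}$, and for large $n$,
\[
 0\le k_{v,v'}\Delta_v\le h_n:=\sum_{v'\preceq w\in W_n}k_wY_w\le1.
\]
Evaluation on $Z_n$ and \eqref{eq:unbiased} give
$\norm{h_nk_{t|n}}\le\delta_n$. Moreover $k_{t|n}\ge p_{t,n-1}$, so
$k_{t|n}\to1$ strongly on $K$. Hence $h_n\to0$ strongly, and
$k_{v,v'}\Delta_v=0$. The case $v'=v$ is \eqref{eq:off}. If $v=t|j$, we
obtain $\Delta_v=k_{v,t|m}\Delta_v$ for all $m\ge j$, so
$q_v\Delta_v=p_t\Delta_v$. Together with \eqref{eq:basic}, this is
\eqref{eq:on}. Since $Y_v$ commutes with $Q_j$, it lies in the algebra
generated by $Q_j$ and $q_vY_v$. The assertion about $\pi(A_\infty)$ follows.

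For $a\in Q$ we have $p_tap_t=\varphi_t(a)p_t$, where $\varphi_t$ is the pure
product state defined by the vectors $\eta_{t|n}$. Also $Qp_tK$ spans a dense
subspace, since $z_t=1$. We may therefore write
\[
 K=H_t\otimes p_tK,\qquad \pi(Q)''=\BB(H_t)\otimes1,
\]
where $H_t$ is the GNS space of $\varphi_t$ and $p_t$ acts on $H_t$ as the
projection onto the cyclic vector. Let $\cN\subseteq\BB(p_tK)$ be the von
Neumann algebra generated by $\pi_t(A)$ and by
\begin{equation}\label{eq:coefficients}
 p_tE_m,\quad p_t\ell^t_j,\quad p_tu^t_j\qquad(m\ge1,\ j\ge0).
\end{equation}
The algebra $\BB(H_t)\mathbin{\bar\otimes}\cN$ is contained in $\pi(A)''$. It
contains $\pi(C)$, because each $E_m$ commutes with $Q$. It then contains
$\pi(A_\infty)$, by the preceding paragraph. By \eqref{eq:offbranch}, and
because $p_{t'}=0$ on $K$ for $t'\ne t$, it contains every generator of $A$.
Thus
\[
 \pi(A)''=\BB(H_t)\mathbin{\bar\otimes}\cN.
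\]
If $\pi$ is a factor representation, then $\cN$ is a factor. By
\eqref{eq:commute}, the operators \eqref{eq:coefficients} commute with
$\pi_t(A)$. The centre of $\pi_t(A)''$ is therefore central in $\cN$, and so
is trivial. This centre contains $\pi_t(1)$, which must be $0$ or $p_t$.
\end{proof}

\subsection{The halving argument}
We define the \emph{address} of a factor representation $\pi$ of $A$, a
finite or infinite sequence in $X$. If all $\pi(z_t)$ vanish, the address is
empty. Otherwise $\pi(z_t)=1$ for exactly one $t$, by
Lemma~\ref{lem:central}, and $t$ is the first entry. If $\pi_t=0$ we stop; if
not, we repeat the procedure with the factor representation $\pi_t$. For
$T\subseteq X$, let $\cF_T$ be the class of direct sums of factor
representations whose addresses have all their entries in $T$.

\begin{theorem}\label{thm:factor}
For every $\pi\in\cF_T$, one has $\pi(A)\subseteq\pi(B_T)''$. In particular,
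$\pi(A)''=\pi(B)''$ for every direct sum $\pi$ of factor representations of
$A$, and $B$ separates the factor states of $A$.
\end{theorem}
\begin{proof}
The projections $\pi(z_t)$ are central and belong to $\pi(C)''$. In each step
below we may therefore treat separately their ranges and the common
orthogonal complement. On the complement, Lemma~\ref{lem:generic} gives
everything that is claimed. On the range of a nonzero $\pi(z_t)$ we have
$t\in T$, and $\pi_t$ is the direct sum of a member of $\cF_T$ and a zero
representation. In that case the weak closure of $\pi_t(B_T)$ is contained in
$\pi(B_T)''$, and so are $p_t\ell^t_j$ and $p_tu^t_j$.

\emph{Step 1: the element $F$.}
We prove by induction on $n$ that every $\pi\in\cF_T$ admits
$b\in\pi(B_T)''$ with
\begin{equation}\label{eq:halving}
 [b,\pi(F)]=0,\qquad 0\le b\le\pi(F)\le b+2^{-n}.
\end{equation}
For $n=0$, take $b=0$. Assume the statement for $n$. By the preliminary
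remarks, we need only treat $\pi\in\cF_T$ with $\pi(z_t)=1$. Let
$\varepsilon$ be the sign of $t$. Apply the inductive hypothesis to the
nondegenerate part of $\pi_t$ and extend by zero. This gives $b'$ in the weak
closure of $\pi_t(B_T)$, commuting with $\pi_t(F)$, such that
$0\le b'\le\pi_t(F)\le b'+2^{-n}$. By \eqref{eq:commute}, the four operators
$b'$, $\pi_t(F)$, $p_t\ell^t_0$, $p_tu^t_0$ commute. Put
\[
 y=(1-p_t)L_\varepsilon+c(p_t\ell^t_0,\,p_tu^t_0,\,b')\in\pi(B_T)''.
\]
Compare this with \eqref{eq:on} for $j=0$, where $q_\varepsilon=1$. Both
expressions are block diagonal with respect to $p_t$. Clamps are
nondecreasing and $1$-Lipschitz, so
\[
 [y,Y_\varepsilon]=0,\qquad 0\le y\le Y_\varepsilon\le y+2^{-n}.
\]
By \eqref{eq:off}, $Y_{-\varepsilon}\in\pi(C)''$. Since
$Y_\varepsilon Y_{-\varepsilon}=0$, we also have $yY_{-\varepsilon}=0$. Hence
\[
 b_0=\tfrac12\bigl(1+\varepsilon(y-Y_{-\varepsilon})\bigr)
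\]
is a positive element of $\pi(B_T)''$ commuting with $F$, and \eqref{eq:F}
gives
\[
 0\le\varepsilon(F-b_0)=\tfrac12(Y_\varepsilon-y)\le2^{-n-1}.
\]
Take $b=b_0$ if $\varepsilon=+$, and take the positive part of
$b_0-2^{-n-1}$ if $\varepsilon=-$. This proves \eqref{eq:halving} for $n+1$.
Consequently $\pi(F)\in\pi(B_T)''$ for every $\pi\in\cF_T$.

\emph{Step 2: the algebra $A_\infty$.}
Suppose that $\pi\in\cF_T$ and $\pi(z_t)=1$. By Step~1, $\pi_t(F)$ lies in
the weak closure of $\pi_t(B_T)$, hence in $\pi(B_T)''$.
Lemma~\ref{lem:branch} gives $\pi(A_\infty)\subseteq\pi(B_T)''$. This
inclusion therefore holds for all $\pi\in\cF_T$.

\emph{Step 3: the remaining generators.}
We show by induction on $h$ that $\pi(\fA^h)\subseteq\pi(B_T)''$ for all
$\pi\in\cF_T$. Step~2 is the case $h=0$. Suppose that $\pi(z_t)=1$, and
consider a generator $\Sigma_{t'}(x)$ of $\fA^{h+1}$. By
\eqref{eq:offbranch} and Step~2, only $p_{t'}\Sigma_{t'}(x)$ needs attention.
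It vanishes unless $t'=t$. In that case it is $p_t\ell^t_j$, $p_tu^t_j$, or
$\pi_t(a)$ with $a\in\fA^h$. The last operator lies in the weak closure of
$\pi_t(B_T)$ by the inductive hypothesis. This completes the induction.

Every direct sum of factor representations belongs to $\cF_X$. If two factor
states agree on $B$, apply the result to the direct sum of their GNS
representations. The states are vector states of this sum, so they agree on
$A$.
\end{proof}

\begin{corollary}[Countable determination]\label{cor:determination}
Let $\phi$ be a pure state of $A$ whose GNS representation $\pi$ lies in
$\cF_T$. Then $\pi|_{B_T}$ is irreducible, and $\phi$ is the only state of
$A$ extending $\phi|_{B_T}$. Such a set $T$ can always be chosen countable.
\end{corollary}
\begin{proof}
Irreducibility follows from Theorem~\ref{thm:factor}, and an address has only
countably many entries. The extensions of the pure state $\phi|_{B_T}$ form a
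closed face of the state space. By the Krein--Milman theorem, it suffices to
consider a pure extension $\phi'$, with GNS representation $\pi'$.

There is a nonzero operator $S$ intertwining $\pi|_{B_T}$ and
$\pi'|_{B_T}$. It intertwines the images of each $z_t\in C^{**}$. So either
both addresses are empty, or they start with the same $t\in T$. In the second
case $S\pi(p_t)\ne0$, because $S$ intertwines $Q$ and $\pi(z_t)=1$. This
operator intertwines $\pi_t$ and $\pi'_t$ on $B_T$, which contains $1$. Hence
$\pi_t$ and $\pi'_t$ are both zero or both factor representations, and the
argument can be repeated. The two addresses are therefore equal.
Theorem~\ref{thm:factor}, applied to $\pi\oplus\pi'\in\cF_T$, gives
$\phi=\phi'$.
\end{proof}

\section{The generated algebras}\label{sec:glue}

We now apply the construction of \cite[\S\S2--4]{Tanaka} to $B$ and $A$
simultaneously. Corollary~\ref{cor:determination} takes the place of
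separability of the base algebra.

\subsection{Pure-state projections and shell links}
Let $e_n\in C_n$ be the rank-one projection onto the tensor product of the
first standard basis vectors of all the factors. Then $e_0=1$ and the $e_n$
decrease. Exactly one state of $C$ takes the value $1$ on every $e_n$. This
pure product state has value $\delta_n^2$ on $k_w$ for $w\in W_n$, so it
annihilates every $z_t$. A pure extension $\phi_o$ to $A$ thus has empty
address. By Corollary~\ref{cor:determination} with $T=\emptyset$, it is the
only state of $A$ with value $1$ on every $e_n$.

Choose pure states $(\phi_i)_{i\in I}$ of $A$, including $\phi_o$, whose GNS
triples $(H_i,\pi_i,\Omega_i)$ represent each irreducible class exactly once.

\begin{lemma}\label{lem:flags}
For each $i\in I$ there are projections $1=e_{i,0}\ge e_{i,1}\ge\cdots$ and
partial isometries $s_{i,n}$, all in $B$, with the following properties. The
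state $\phi_i$ is the only state of $A$ with value $1$ on every $e_{i,n}$;
the projection $e_{i,n}$ is unitarily equivalent to $e_n$ in $B$; and
\[
 s_{i,n}^*s_{i,n}=e_{i,n}-e_{i,n+1},\qquad s_{i,n}s_{i,n}^*=e_n-e_{n+1}.
\]
For $i=o$ we may take $e_{o,n}=e_n$ and $s_{o,n}=e_n-e_{n+1}$.
\end{lemma}
\begin{proof}
Choose a countable $T$ for $\phi_i$ as in Corollary~\ref{cor:determination}.
A separable subalgebra of a simple $C^*$-algebra is contained in a separable
simple subalgebra \cite[II.8.5]{Blackadar}. By Proposition~\ref{prop:simple},
there is thus a separable simple $D$ with $B_T\subseteq D\subseteq B$. Both
$\pi_i$ and $\pi_o$ are irreducible on $D$, so $\phi_i|_D$ and $\phi_o|_D$
are pure.

By the theorem of Kishimoto, Ozawa and Sakai \cite{KOS}, any two pure states
of a separable simple unital $C^*$-algebra differ by an approximately inner
automorphism. Choose such an automorphism $\alpha$ of $D$ with
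$\phi_i\circ\alpha=\phi_o|_D$, and put $e_{i,n}=\alpha(e_n)$. Suppose that a
state $\omega$ of $A$ has value $1$ on all $e_{i,n}$. Any state extension of
$\omega\circ\alpha$ to $A$ equals $\phi_o$. Hence $\omega|_D=\phi_i|_D$, and
$\omega=\phi_i$ by Corollary~\ref{cor:determination}.

Projections at distance less than $1$ are unitarily equivalent. So $\alpha$
maps each projection to a unitarily equivalent one. Applied to $e_n$ and
$e_n-e_{n+1}$, this gives the other assertions.
\end{proof}

Put $P_i=\inf_ne_{i,n}\in B^{**}$. The corner $P_iA^{**}P_i$ has exactly one
normal state, so $P_i$ is the minimal projection of $A^{**}$ supporting
$\phi_i$. In particular,
\begin{equation}\label{eq:minimal}
 P_iaP_i=\phi_i(a)P_i,\qquad P_iaP_{i'}=0\qquad(a\in A,\ i\ne i').
\end{equation}
The $s_{i,n}$ have orthogonal initial projections and orthogonal final
projections. Their sum converges strongly, together with its adjoint, to an
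element $S_i\in B^{**}$ with $S_i^*S_i=1-P_i$ and $S_iS_i^*=1-P_o$.

\subsection{The atomic model}
Let $z$ be the sum of the central supports of the $P_i$ in $A^{**}$, and put
$H=\bigoplus_iH_i$. Then $zA^{**}=\prod_i\BB(H_i)$, and we regard
\[
 A^{**}\subseteq(1-z)A^{**}\oplus\BB(H).
\]
Let $\Pi$ be the projection onto the second summand. By
Theorem~\ref{thm:factor}, $\pi_i(B)\Omega_i$ is dense in $H_i$. The elements
$bP_ib'$ with $b,b'\in B$ therefore span a weakly dense subspace of
$\BB(H_i)$, and
\begin{equation}\label{eq:atomic}
 zA^{**}\subseteq B^{**}.
\end{equation}
Define
\begin{gather*}
 U_i=S_i+\ip{\,\cdot\,}{\Omega_i}\Omega_o,\\
 \cB=C^*(B,U_i:i\in I),\qquad \cA=C^*(A,U_i:i\in I),
\end{gather*}
where the rank-one term lies in $\BB(H)$. That term has initial projection
$P_i$ and final projection $P_o$. So $U_i$ is unitary, $U_o=1$, and
\begin{equation}\label{eq:finite}
 U_i(1-e_{i,n})=\sum_{m<n}s_{i,m}\in B,\qquad U_ie_{i,n}U_i^*=e_n.
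\end{equation}

\begin{proposition}\label{prop:proper}
The algebra $\Pi(\cB)$ is irreducible on $H$, and $F\in\cA\setminus\cB$.
\end{proposition}
\begin{proof}
By \eqref{eq:atomic}, an operator commuting with $\Pi(B)$ is scalar on each
$H_i$. If it also commutes with each $\Pi(U_i)$, these scalars agree, since
$U_i\Omega_i=\Omega_o$. This proves irreducibility.

We have $(1-z)U_i=(1-z)S_i$ and $z\in B^{**}$, so
$(1-z)\cB\subseteq B^{**}$. If $F$ belonged to $\cB$, then
\eqref{eq:atomic} would give $F=zF+(1-z)F\in B^{**}\cap A=B$. This
contradicts Proposition~\ref{prop:distance}.
\end{proof}

\subsection{Representations of the generated algebras}
Let $(D,\cD)$ denote either $(B,\cB)$ or $(A,\cA)$.

\begin{proposition}\label{prop:dichotomy}
Let $\rho:\cD\to\BB(K)$ be a factor representation, and put $\sigma=\rho|_D$.
Either $\rho$ is equivalent to a multiple of $\Pi|_{\cD}$, or
$\sigma(P_i)=0$ for all $i$ and $\rho(\cD)''=\sigma(D)''$.
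\end{proposition}
\begin{proof}
Apply $\rho$ to \eqref{eq:finite} and take strong limits on $K$. We obtain
\begin{equation}\label{eq:represented}
 \rho(U_i)=\sigma(S_i)+\rho(U_i)\sigma(P_i),\qquad
 \rho(U_i)\sigma(P_i)\rho(U_i)^*=\sigma(P_o).
\end{equation}
Put $K_o=\sigma(P_o)K$. If $K_o=0$, then all $\sigma(P_i)$ vanish and
$\rho(U_i)=\sigma(S_i)\in\sigma(D)''$. This is the second alternative.

Suppose that $K_o\ne0$. For $\eta\in K_o$, the vector $\rho(U_i)^*\eta$ lies
in $\sigma(P_i)K$. By \eqref{eq:minimal}, the formula
\[
 \Gamma\bigl(\pi_i(a)\Omega_i\otimes\eta\bigr)=\sigma(a)\rho(U_i)^*\eta
 \qquad(a\in D,\ i\in I)
\]
preserves inner products. It defines an isometry $\Gamma:H\otimes K_o\to K$.
This isometry intertwines $\Pi(a)\otimes1$ with $\sigma(a)$ for $a\in D$, and
by normality for $a\in D^{**}$. In particular this holds for $S_i$ and $P_i$.
For $\xi\in H$, it follows that
\[
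 \rho(U_i)\sigma(P_i)\Gamma(\xi\otimes\eta)
 =\ip{\xi}{\Omega_i}\,\rho(U_i)\Gamma(\Omega_i\otimes\eta)
 =\ip{\xi}{\Omega_i}\,\Gamma(\Omega_o\otimes\eta).
\]
By \eqref{eq:represented}, $\Gamma$ intertwines the unitaries
$\Pi(U_i)\otimes1$ and $\rho(U_i)$, and hence their inverses. Thus $\rho$
contains the irreducible representation $\Pi|_{\cD}$. Being a factor
representation, it is a multiple of it.
\end{proof}

\begin{theorem}\label{thm:glued}
The algebras $\cB$ and $\cA$ are simple and nuclear. Every irreducible
representation of either is equivalent to the restriction of $\Pi$, and $\cB$
separates the factor states of $\cA$.
\end{theorem}
\begin{proof}
\emph{Irreducible representations and simplicity.}
Every irreducible representation of $D$ is equivalent to some $\pi_i|_D$. For
$D=B$, this follows by extending a pure state to $A$ and using
Theorem~\ref{thm:factor}. Let $\rho$ be an irreducible representation of
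$\cD$. In the second alternative of Proposition~\ref{prop:dichotomy},
$\sigma$ would be irreducible and would annihilate all $P_i$, although
$\pi_i(P_i)\ne0$. So $\rho$ is equivalent to $\Pi|_{\cD}$. Thus $\cD$ has
only one primitive ideal. Every proper closed ideal, including $0$, is an
intersection of primitive ideals, so $\cD$ is simple.

\emph{Factor states.}
In either alternative, a factor representation of $\cA$ restricts to a direct
sum of factor representations of $A$. If $\rho$ is a direct sum of two factor
representations of $\cA$, Theorem~\ref{thm:factor} therefore gives
$\rho(A)\subseteq\rho(B)''$. Hence $\rho(\cA)\subseteq\rho(\cB)''$, and two
factor states that agree on $\cB$ are equal.

\emph{Nuclearity.}
Let $\rho$ be a factor representation of $\cD$. By
Proposition~\ref{prop:dichotomy} and Theorem~\ref{thm:factor}, the factor
$M=\rho(\cD)''$ is of type~I or equals $\rho(B)''$. Since $B$ is nuclear, the
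product map on $M\odot M'$ is continuous for the minimal norm. For any
$C^*$-algebra $G$, an irreducible representation of $\cD\otimes_{\max}G$ is
the product of a factor representation of $\cD$ and a commuting
representation of $G$. It therefore factors through $\cD\otimes_{\min}G$, and
the two tensor norms coincide.
\end{proof}

\section{The tracial representation}\label{sec:trace}

Each generator is approximated from an earlier algebra with an error of small
trace. As in \cite[\S5]{Tanaka}, this determines all state extensions of
$\tau$. Let $z_\tau\in C^{**}\subseteq\cA^{**}$ be the support of $\tau$ in
$C^{**}$, and identify $\cR=z_\tau C^{**}$ with the hyperfinite
$\mathrm{II}_1$ factor $\pi_\tau(C)''$. A bounded sequence of positive
elements of $\cR$ converges strongly to zero if its traces do.

\begin{proposition}\label{prop:trace}
The map $\Theta(a)=az_\tau$ is a unital $*$-homomorphism from $\cA$ to $\cR$,
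and $\tau\circ\Theta$ is the only state of $\cA$ extending $\tau$.
\end{proposition}
\begin{proof}
Let $\cA_\tau$ be the set of $a\in\cA$ such that $az_\tau$ and $a^*z_\tau$
belong to $\cR$. Its elements commute with $z_\tau$. So $\cA_\tau$ is a
$C^*$-algebra containing $C$, on which $\Theta$ is a $*$-homomorphism. We
check that it contains all generators.

Let $v\in W_j$. By \eqref{eq:recursion}, $u_{v,w}-\ell_{v,w}$ vanishes
wherever one of the coordinates $g_{j+1},\dots,g_n$ is a padding value. Thus
$h_n=\sum_{v\preceq w\in W_n}k_{v,w}(u_{v,w}-\ell_{v,w})\in C$ satisfies
$\tau(h_n)\le2^{j-n}$. By \eqref{eq:remainder},
\[
 (Y_v-L_{v,n})^2\le Y_v-L_{v,n}\le h_n.
\]
Hence $L_{v,n}z_\tau\to Y_vz_\tau$ strongly, and
$A_\infty\subseteq\cA_\tau$.

For a generator $a=\Sigma_t(x)$ of $A$, both $a(1-q_{t|n})$ and
$a^*(1-q_{t|n})$ lie in $A_\infty$ by \eqref{eq:local}. Since
$q_{t|n}z_\tau\to0$ strongly, $a\in\cA_\tau$. So $A\subseteq\cA_\tau$.

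Finally, $U_i(1-e_{i,n})$ and $U_i^*(1-e_n)$ lie in $B$ by
\eqref{eq:finite}. Lemma~\ref{lem:flags} gives
$\tau(\Theta(e_{i,n}))=\tau(e_n)\to0$, so $U_i\in\cA_\tau$ in the same way.
Therefore $\cA_\tau=\cA$.

If a state $\Phi$ of $\cA$ extends $\tau$, it agrees with $\tau$ on $C^{**}$.
In particular $\Phi(z_\tau)=1$, and
$\Phi(a)=\Phi(az_\tau)=\tau(\Theta(a))$ for all $a\in\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inclusion $\cB\subseteq\cA$ is proper by Proposition~\ref{prop:proper},
and both algebras are infinite-dimensional because they contain $C$.
Theorem~\ref{thm:glued} gives simplicity, nuclearity, (1) and~(2).

By Proposition~\ref{prop:trace}, the only state extension of $\tau$ to $\cA$
is the trace $\tau\circ\Theta$. The same follows for $\cB$, since states of
$\cB$ extend to $\cA$. Any tracial state of either algebra extends the unique
trace of $C$, so there is no other. The GNS representation is $\Theta$,
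acting on the separable GNS space of $(C,\tau)$. It is faithful because the
algebras are simple. This proves~(3).
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{corollary}\label{cor:size}
Both separable Stone--Weierstrass theorems fail if norm separability is
weakened to the existence of a faithful representation on a separable Hilbert
space. They fail for a pair of simple nuclear $C^*$-algebras of norm density
$2^{\aleph_0}$ that are strongly dense in the hyperfinite $\mathrm{II}_1$
factor.
\end{corollary}
\begin{proof}
We have $\pi_\tau(C)\subseteq\Theta(\cB)\subsetneq\Theta(\cA)\subseteq\cR$,
and $\cR$ has cardinality $2^{\aleph_0}$. Conversely, a counterexample to
Naimark's problem needs at least $2^{\aleph_0}$ generators
\cite[Proposition~6]{AW}.
\end{proof}

\begin{corollary}\label{cor:homeomorphism}
Every pure state of $\cB$ has a unique state extension to $\cA$, and
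restriction is a weak$^*$ homeomorphism between the two pure state spaces.
There is no conditional expectation from $\cA$ onto $\cB$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, restriction is a continuous bijection between the
pure state spaces. The extensions of a pure state of $\cB$ form a closed face
with only one extreme point, so the extension is unique. If pure states
$\phi_\lambda$ of $\cB$ converge to a pure state $\phi$, every cluster point
of their extensions extends $\phi$. Compactness of the state space now gives
continuity of the inverse.

If $E:\cA\to\cB$ were a conditional expectation, uniqueness would give
$\phi\circ E=\phi$ for every pure state $\phi$ of $\cA$. Then $E(F)=F$,
contrary to Proposition~\ref{prop:proper}.
\end{proof}

\section*{AI use statement}
The construction, the proofs and the text were produced by an AI system,
Claude. They have not been refereed or formally verified.

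\end{document}
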